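# The Glassey conjecture holds in dimension four and fails in every higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glassey conjectured that $\Box u=|u_t|^p$ on $\mathbb R^{1+n}$ has global solutions for all small smooth compactly supported data exactly when $p>1+2/(n-1)$. We prove this for $n=4$ without symmetry assumptions, and disprove it for every $n\ge5$. For $n=5$ the critical exponent is the golden ratio.

## 1. Introduction

Consider real solutions of
$$\Box u:=u_{tt}-\Delta u=|u_t|^p,\qquad (u,u_t)|_{t=0}=\varepsilon(f,g),\qquad f,g\in C_c^\infty(\mathbb R^n).\tag{1.1}$$
Put $m=(n-1)/2$ and $p_G=1+1/m$. Glassey [G] conjectured that small data give global solutions if and only if $p>p_G$. The best previous results are these.

- Zhou [Z] proved blow-up for $p\le p_G$, with upper bounds on the lifespan.
- Hidano–Tsutaya [HT] and Tzvetkov [Tz] proved the conjecture for $n=2,3$.
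- For $n\ge4$, Hidano–Wang–Yokoyama [HWY] proved global existence for **radial** data and $p_G<p<1+2/(n-2)$, and sharp radial lifespans for $p\le p_G$.

Smooth nonlinearities such as $u_t^2$ are covered by the classical vector field method. For nonradial data and $p$ near $p_G$, the conjecture was open in every dimension $n\ge4$; see [DW, DLW].

A *solution* will mean a distributional solution with $\partial u\in L^\infty_tL^2_x$ and $\int\|\partial u\|_{L^\infty_x}^{p-1}dt<\infty$ on bounded time intervals. Solutions are unique by the energy inequality, and classical solutions of (1.1) belong to this class. Let $\varphi=(1+\sqrt5)/2$.

**Theorem 1.** Let $n=4$ and $p>5/3$, or $n=5$ and $p>\varphi$. Then (1.1) has a global solution for all small $\varepsilon$. If $n=4$, the lifespan is at least $\exp(c\varepsilon^{-2/3})$ for $p=5/3$, and at least $c\varepsilon^{-2(p-1)/(5-3p)}$ for $3/2<p<5/3$. The same holds for the nonlinearity $a|u_t|^p+b|\nabla u|^p$.

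**Theorem 2.** Let $n\ge5$ and $p_G<p<\varphi$.

(a) For every $j$ there are data in $C_c^\infty(B_1)$, arbitrarily small in $C^j$, with no global solution. The same is true of all data that agree with them on $\{x_1>0\}$.

(b) There is one pair $f,g\in C_c^\infty$ such that (1.1) has no global solution for any $\varepsilon\in\{1,\frac12,\frac13,\dots\}$.

The range in Theorem 2 is nonempty, since $p_G\le3/2$. The lifespans in Theorem 1 match those of [Z]. We do not decide the endpoint $p=\varphi$, the exact range of global existence for $n\ge6$, or whether some weaker kind of solution continues past blow-up.

**Methods.** Theorem 1 uses the key idea of Wang [W]: carry Morawetz local energy estimates to fractional regularity by interpolation, and close them with trace inequalities and a weighted fractional chain rule. We apply this idea to translations and rotations together, up to the order $p+\frac12$. That threshold goes back to Bourdaud–Meyer, Oswald and Kateb; see [K, PT].

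Theorem 2 exploits the singularity responsible for this threshold. That rough nonlinearities create singularities from smooth data is known for other equations [CDW, PT]. Our superposition of many scales is inspired by Lindblad's counterexamples [L].

## 2. Proof of Theorem 1

**Lemma 2.1.** Let $2<s<3$ and $s<p+\frac12$. For $f:\mathbb R^n\to\mathbb R^d$,
$$\||f|^p\|_{H^s}\lesssim\|f\|_\infty^{p-1}\|f\|_{H^s}.$$

*Proof.* Since $|f|^p=c\int_{S^{d-1}}|f\cdot\omega|^pd\omega$, we may take $d=1$. Treating each coordinate separately, we may take $n=1$. By approximation and homogeneity, let $f\in C_c^\infty$ and $\|f\|_\infty=1$. We must bound $\iint|\Delta_h^3|f|^p|^2|h|^{-1-2s}dh\,dx$, where $\Delta_h^3$ is the third difference.

Put $1/L(x)=|f'|+|f''|^{1/2}$. By Gagliardo–Nirenberg, $\int L^{-2s}\lesssim\|f\|_{H^s}^2$. This handles $|h|\ge L$.

For $|h|\le L$, replace $f(x+\cdot)$ by its quadratic Taylor polynomial $P_x$. The error is acceptable, because Plancherel gives
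$$\iint|f(x+h)-P_x(h)|^2|h|^{-1-2s}dh\,dx\lesssim\|f\|_{H^s}^2.$$
Put $1/\rho=|f'/f|+|f''/f|^{1/2}$ and $p_1=\min(p,s-\frac14)$, so that $2p_1>s$. The third difference of $|P_x|^p$ is $O(|f|^{p_1}|h/\rho|^3)$ for $|h|\le c\rho$. It is $O(\max(|f'h|,|f''|h^2)^{p_1})$ for $c\rho\le|h|\le L$, and there this maximum is $\gtrsim|f|$. Hence the $h$-integral is
$$\lesssim L^{-2s}+|f|^{-b}|f'|^{2s},\qquad b=2(s-p_1)\in(0,1).$$
Integrating by parts as in [LV], after regularizing $|f|^{-b}$,
$$\int|f|^{-b}|f'|^{2s}\lesssim\int|f|^{1-b}|f'|^{2s-2}|f''|\le\int L^{-2s}.\qquad\blacksquare$$

Let $Y$ denote the fields $\partial_i$ and $Y_{ij}=x_i\partial_j-x_j\partial_i$. Let $X^s$ be the domain of $\mathcal L^{s/2}$, where $\mathcal L=1-\Delta-\Delta_{S^{n-1}}$. These spaces form an interpolation scale, and $\|f\|_{X^k}\approx\|Y^{\le k}f\|_2$ for integers $k$.

Let $\chi_R$, $R=1,2,4,\dots$, be a radial partition of unity with $\langle x\rangle\approx R$ on $\operatorname{supp}\chi_R$. Let $\tilde\chi_R$ be slightly larger cutoffs. Interpolation between $s=0$ and $s=3$ gives $\|f\|_{X^s}^2\approx\sum\|\chi_Rf\|_{X^s}^2$. It also gives $\|\chi_Rf\|_{X^s}\approx R^m\|\chi_Rf\|_{H^s(\mathbb R\times S^{n-1})}$, with $H^s(\mathbb R^n)$ used near the origin. Lemma 2.1 in charts and Sobolev embedding yield
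$$\|\chi_R|w|^p\|_{X^s}\lesssim\|\tilde\chi_Rw\|_\infty^{p-1}\|\tilde\chi_Rw\|_{X^s},\tag{2.1}$$
$$\|\tilde\chi_Rw\|_\infty\lesssim R^{-m}\|\tilde\chi_Rw\|_{X^s}\qquad(s>n/2).\tag{2.2}$$

Define
$$\|w\|_{E^s}=\|w\|_{L^\infty X^s}+\sup_RR^{-1/2}\|\chi_Rw\|_{L^2X^s},$$
$$\|G\|_{N^s}=\inf_{G=G_1+G_2}\Big(\|G_1\|_{L^1X^s}+\sum_RR^{1/2}\|\chi_RG_2\|_{L^2X^s}\Big).$$
The Morawetz estimate ([MT]; see also the appendix of [W]) is the case $s=0$ of
$$\|\partial u\|_{E^s}\lesssim\|\partial u(0)\|_{X^s}+\|\Box u\|_{N^s},\qquad0\le s\le3.\tag{2.3}$$
Commuting with $Y$ gives $s=3$. Interpolating on each pair of annuli gives the rest.

**Lemma 2.2.** Let $n=5$, $2<s<5/2$ and $0<b<s-1$. For all $q>2$ close to $2$, the norm $\|\langle x\rangle^b\partial u\|_{L^q_tL^\infty_x}$ is bounded by the right side of (2.3).

*Proof.* By the dual local energy estimate and the Christ–Kiselev lemma [CK], it suffices to treat $w=e^{it|D|}f$. Suppose $\|f\|_2=1$ and $f$ has $\mathcal L^{1/2}$-spectrum in $[\lambda,2\lambda)$.

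Following [KT], split frequency space smoothly into cubes $Q$ of side $\nu$, where $1\le\nu\lesssim\lambda$. By stationary phase, the kernel of $P_Q^2e^{it|D|}$ is $O(\nu^5(1+|t|\nu^2/\lambda)^{-2})$. Put
$$M_\nu w=(\lambda/\nu)^{1/2}\Big(\sum_Q\|P_Qw\|_\infty^2\Big)^{1/2}.$$
By $TT^*$ and Young's inequality, $\|M_\nu Y^\alpha w\|_{L^2_t}\lesssim\lambda^{1+|\alpha|}\nu$.

Let $1\ll R\le\lambda$ and $|x|=r\approx R$. Choose coordinates $(x_1,y)$ with $x=(r,0)$. A tube $\{|\xi_y|\lesssim\nu,\ |\xi|\lesssim\lambda\}$ meets $O(\lambda/\nu)$ cubes. So $|\int k(y)w(r,y)dy|\lesssim\|k\|_1M_\nu w$ whenever $\hat k$ is supported in $|\xi_y|\lesssim\nu$.

Since $x_1\partial_j=Y_{1j}+y_j\partial_1$, the function $\Delta_yw$ equals $4r^{-1}\partial_1w$ plus a combination of terms $r^{-2}y^\alpha Y^{\le2}w$ with $|\alpha|\le2$. A Littlewood–Paley decomposition in $y$ therefore gives
$$|w(x)|\lesssim M_{\lambda/R}w+\sum_{\nu>\lambda/R}\nu^{-2}\big(R^{-2}M_\nu Y^{\le2}w+R^{-1}M_\nu\nabla w\big).$$
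The right side does not depend on the direction of $x$. Hence $\|\chi_Rw\|_{L^2L^\infty}\lesssim\lambda^2/R$. For bounded $R$ this follows from $M_\lambda$.

For $R\ge\lambda$, (2.2) and (2.3) give the bound $\lambda^{5/2+}R^{-3/2}$. In all cases we get $\lambda^{s'+}R^{1-s'}$ for $2<s'<5/2$. Take $b+1<s'<s$, interpolate with $\|w\|_\infty\lesssim\lambda^{5/2}$, and sum over $R$ and $\lambda$. ∎

*Proof of Theorem 1.* Let $F(\partial u)$ be the nonlinearity.

If $n=4$ and $p>3/2$, or $n=5$ and $p>2$, choose $s>n/2$ as in Lemma 2.1. On $[0,T]$, with $T\ge2$, place the annuli $R\le T$ in $G_2$ and the others in $G_1$. By (2.1) and (2.2),
$$\|F(\partial u)\|_{N^s}\lesssim\|\partial u\|_{E^s}^p\sum_{R\le T}R^{1-m(p-1)}.$$
The sum is bounded if $p>p_G$. Otherwise it is $\ll\varepsilon^{1-p}$ up to the stated lifespans.

If $n=5$ and $\varphi<p\le2$, then $p(p-1)>1$. So we can choose $s<p+\frac12$, and $b,q$ as in Lemma 2.2, with $(b+1/q)(p-1)>1$. Add the norm of that lemma to $E^s$. If the total norm is $O(\varepsilon)$, there are $h$ with $\|h\|_{L^q}\le1$ and $c>0$ such that
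$$\|\tilde\chi_R\partial u(t)\|_\infty^{p-1}\lesssim(\varepsilon R^{-b}h(t))^{p-1}\le\varepsilon^{p-1}\max(h(t)^q,R^{-1-c}).$$
Place each pair $(t,R)$ in $G_1$ or $G_2$ according to which term is larger. Then $\|F(\partial u)\|_{N^s}\lesssim\varepsilon^p$.

In both cases the Picard iterates have norm $O(\varepsilon)$. The same splittings with $s=0$ show that they contract in $E^0$. The limit inherits the bounds. ∎

## 3. Set-up for Theorem 2

From now on $n\ge5$, $p_G<p<\varphi$, and
$$F(v)=|v|^p,\qquad\gamma=\frac1{p-1}\in(1,m),\qquad\kappa=1-p(p-1)>0,\qquad\beta=2(m-p)>0.$$
Write $x=(x_1,y)$, $\sigma=(x_1-t)/2$, $\tau=(x_1+t)/2$ and $q=|x|-t$. Then
$$\Box=-\partial_\sigma\partial_\tau-\Delta_y,\qquad2\partial_t=\partial_\tau-\partial_\sigma,\qquad2\partial_1=\partial_\tau+\partial_\sigma.$$

The mechanism is as follows. If $u_t$ vanishes to first order on a piece of the null plane $\sigma=0$, the nonlinearity emits a wave with a cusp $\sigma^p$. This wave decays only like $t^{-p}$, and $t^{-p(p-1)}$ is not integrable. We superpose cusps of many widths, so that the wave varies slowly across scales and follows an ODE until it blows up.

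**Parameters.** We choose, in this order, $K$ large, $\delta$ small, $\eta$ small and $\varepsilon$ small. Put
$$N=\lceil\delta^{-2\gamma}\rceil,\qquad t_0=4^{N+4},\qquad\ell=\varepsilon^\eta,\qquad\Lambda=\varepsilon^p\ell.$$
Define $T$ by $\Lambda^{p-1}T^\kappa=2\gamma\kappa$. Put $\theta(t)=(t/T)^{\kappa/6}$, so that $\theta\gtrsim\varepsilon^{(p-1)/2}$. The initial time is $t_0$.

Constants in $\lesssim$ may depend on $n,p,K$ and the number of derivatives. Those in $\lesssim_*$ and $O_*$ may also depend on $\delta,\eta$. None depends on $\varepsilon$. Outside Section 5 we use at most $L=L(n,p)$ derivatives. So the exponent in a loss $\ell^{-C}$ does not depend on $\eta$.

We work in $\sigma\ge0$, $q\le1$, $t\ge t_0$, and put
$$\varrho=(1+\sigma t+|y|^2)^{1/2},\qquad\bar q=\varrho^2/t\approx q+1/t.$$
A function $f$ *has amplitude* $B$ if
$$|\partial_1^j\partial_y^\alpha f|\lesssim B\,\varrho^{-|\alpha|}\bar q^{-j}(\bar q/\sigma)^{(j-p)_+}\qquad(j+|\alpha|\ge1).$$

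### A positive background

**Lemma 3.1.** There is a smooth radial solution $u_B$ on $\{q\ge0,\ t\ge t_0\}$, vanishing for $q\ge1$, with all derivatives $O(\varepsilon)$. The function $v_B=\partial_tu_B$ satisfies
$$v_B\approx\varepsilon t^{-m}\quad(q\le\tfrac34),\qquad|\partial_1^j\partial_y^\alpha v_B|\lesssim\varepsilon t^{-m-|\alpha|/2}\quad(\sigma\ge0).$$
Moreover $k(y):=\varepsilon^{-1}\partial_\sigma v_B|_{t=t_0,\sigma=0}\approx t_0^{-m}$ for $|y|\le2^{N+1}$.

*Proof.* Take $G$ smooth and positive on $[0,1)$, with $G'>0$ on $[0,\frac14]$, $G=e^{-1/(1-q)}$ just below $1$, and $G=0$ on $[1,\infty)$. For $U=r^mu_B$, solve
$$U_{tt}-U_{rr}=-m(m-1)r^{-2}U+r^{-m(p-1)}|U_t|^p,\qquad(U,U_t)|_{t_0}=\varepsilon\Big(\int_q^1G,\ G\Big).$$
Along backward characteristics $q$ does not decrease, and $G(q')\lesssim G(q)$ for $q'\ge q$. Both coefficients are integrable in time. So d'Alembert's formula is a contraction in the norm $\sup|\partial U|/G$, and all iterates satisfy $U_t=\varepsilon G\,(1+O(t_0^{-1}+\varepsilon^{p-1}))$.

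By induction on $j$, the iterates satisfy $|\partial_r^j\partial U|\lesssim_{j,\nu}\varepsilon G^{1-\nu}$ for all small $\nu>0$. Indeed, the lower-order bounds give $\partial_r^jU_t^p=pU_t^{p-1}\partial_r^jU_t+O(\varepsilon^pG)$, and the first term is absorbed as before.

The derivative bounds follow, since $|y|\lesssim t^{1/2}$. The data and the equation give $k=r^{-m}(2G'+O(t_0^{-1}+\varepsilon^{p-1}))$. ∎

Write $\mathcal N(z)=F(v_B+z)-F(v_B)$.

### The cusp profile

Take $\mu_1\in C_c^\infty(|y|<1)$ with $\mu_1\ge0$ and $\hat\mu_1\ge0$. Define
$$H_1(\xi,y)=\int_0^\infty e^{-\xi/s}(e^{s\Delta_y}\mu_1)(y)\,s^{p-1}ds=C\int(4\xi+|y-y'|^2)^{p-m}\mu_1(y')\,dy',$$
normalized by $H_1(0,0)=1$. We record three properties.

- The second formula shows that $\tau^{-p}H_1(\sigma\tau,y)$ is a free wave in $\sigma>0$. Indeed, every function $\tau^{-m}G(\sigma+|y|^2/4\tau)$ is one.
- The first formula shows that $H_1(|\xi|,y)$ has a nonnegative integrable Fourier transform. In particular it has a strict maximum at the origin.
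- Put $\rho^2=1+\xi+|y|^2$. Then $H_1\approx\rho^{-\beta}$ and $|\partial_\xi^j\partial_y^\alpha H_1|\lesssim\rho^{-\beta-2j-|\alpha|}(\rho^2/\xi)^{(j-p)_+}$. The last factor is absent for $\rho\ge2$. Since $e^{s\Delta}\mu_1=\mu_1+O(s)$, the same derivatives of $H_1-\Gamma(-p)\mu_1\xi^p$ are locally $O(\xi^{-(j-2)_+})$. Here $\Gamma(-p)>0$.

Set
$$H(\xi,y)=\delta H_1(\xi,y)+\frac{1-\delta}N\sum_{i=1}^NH_1(4^{-i}\xi,2^{-i}y).$$
Its cusp is $\mu(y)\xi^p$, where $\mu\ge0$ is smooth and supported in $|y|\le2^N$. Unless stated otherwise, $H$ is evaluated at $\xi=\sigma\tau$. Put
$$c(\varrho)=\varrho^{-\beta}+N^{-1}(1+2^{-N}\varrho)^{-\beta},\qquad c_\delta(\varrho)=\delta\varrho^{-\beta}+N^{-1}(1+2^{-N}\varrho)^{-\beta}.$$
Summing geometric series shows that $H$ has amplitude $c_\delta$, and that
$$H\approx\sum_{\rho\ge\varrho\text{ dyadic}}c(\rho),\qquad0\le1-H=\min(1,N^{-1}\log_2\varrho)+O(\delta).\tag{3.1}$$
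Since $H\gtrsim c$ and $N^{1-p}\le\delta^2$, we also have
$$H^{p-2}c_\delta^2\lesssim\delta^2c.\tag{3.2}$$

## 4. Linear estimates

For $0\le\lambda\le\frac12$ let $\Gamma_\lambda(t)=\{x:\sigma\ge T^{-2},\ q\ge\lambda\}$. Backward light cones from these sets stay in them.

Let $\|\cdot\|_\lambda$ be the restriction norm on $\Gamma_\lambda(t)$ of the Wiener algebra, whose norm is $(2\pi)^{-n}\|\hat f\|_1$. Let $\mathcal U(t)$ denote either $\cos(t|D|)$ or $\partial_1|D|^{-1}\sin(t|D|)$. By finite speed of propagation, $\mathcal U(t-s)$ is a contraction for these norms from time $s$ to time $t$.

To record decay, put $A_1=\Lambda t^{-p}c(\varrho)$ and $A_2=\varepsilon t^{-m}\bar q^{1/4}$. Define
$$\omega_j=\bar q^{-j}\Big[A_1(\bar q/\sigma)^{(j-p)_+}+A_2(\bar q/\sigma)^{(j-m-1/4)_+}\Big],\qquad\Omega=\Lambda t^{-p}H+\varepsilon t^{-m}.$$
For $f$ on $\Gamma_0(t)$ vanishing for $q\ge\frac12$, let $\|f\|_{\mathcal S(t)}$ be the best constant $C$ in
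$$|\partial_1^j\partial_y^\alpha f|\le C\varrho^{-|\alpha|}\omega_j,\qquad1\le j+|\alpha|\le L.\tag{4.1}$$
Define $\mathcal S'(t)$ in the same way with $\omega_{j+1}$, including $j=|\alpha|=0$. Note that $\omega_j\omega_{j'}\lesssim\Omega\,\omega_{j+j'}$. Integration in $x_1$ gives $|f|\lesssim\Omega\|f\|_{\mathcal S}$ and $\|\int_{x_1}^\infty E\|_{\mathcal S}\lesssim\|E\|_{\mathcal S'}$.

**Lemma 4.1.** Let $t\ge s\ge t_0$.

(a) With a fixed loss of derivatives, $\|\mathcal U(t-s)f\|_{\mathcal S(t)}\lesssim(1+\log\frac ts)\|f\|_{\mathcal S(s)}$.

(b) If $f$ vanishes for $q\ge1$ and has amplitude $B$ at time $t$, then $\|f\|_\lambda\lesssim\sum_\rho\sup_{\varrho\approx\rho}B$. The sum is over dyadic $\rho$ with $1+t\lambda\lesssim\rho^2\lesssim t$.

(c) If $f$ vanishes for $q\ge\frac12$ at time $s$, then
$$\|\cos((t-s)|D|)f\|_\lambda\le\Big(\frac12+\frac C{1+t-s}\Big)\|f\|_\lambda.$$

*Proof.* At time $s$, decompose $\partial_1^nf$ dyadically in $\sigma\approx d$. Decompose each piece dyadically in $y$, starting from the ball of radius $(1+sd)^{1/2}$, so that $\varrho\approx\rho$ on each new piece. Extend the pieces with $d\approx T^{-2}$ across the boundary. Integrate $n$ times from $x_1=+\infty$ and cut off at $\sigma=-d$.

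On $\Gamma_0(s)$ this gives $f=\sum a_{d,\rho}f_{d,\rho}$, where $\rho^2\gtrsim1+sd$. The *atom* $f_{d,\rho}$ is supported in $|\sigma|\lesssim d$, $|y|\lesssim\rho$, and satisfies $|\partial_1^j\partial_y^\alpha f_{d,\rho}|\lesssim d^{-j}\rho^{-|\alpha|}$. By scaling, atoms have bounded Wiener norm.

(b) Take $s=t$. Then $a_{d,\rho}=(td/\rho^2)^p\sup_{\varrho\approx\rho}B$, and only atoms with $\rho^2\gtrsim t\lambda$ meet $\Gamma_\lambda(t)$. Summing proves (b).

(a) If $\|f\|_{\mathcal S(s)}=1$, we may take
$$a_{d,\rho}=\Lambda c(\rho)d^p\rho^{-2p}+\varepsilon d^{m+1/4}\rho^{-2m},$$
which does not depend on $s$. Conversely, any atomic sum at time $t$ with these coefficients satisfies (4.1). At a given point only $\rho\gtrsim\varrho$ and $\sigma\lesssim d\lesssim\rho^2/t$ contribute, and both sums are geometric.

Put $\tilde\rho=\max(\rho,\sqrt{td})$. We claim that, in $\sigma\ge0$, the function $\mathcal U(t-s)f_{d,\rho}$ is $(\rho/\tilde\rho)^{2m}$ times a $(d,\tilde\rho)$ atom. The support property follows from finite speed. If $td\lesssim\rho^2$, the bounds follow from the Wiener norm.

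Otherwise $t-s\approx t$. The dispersive estimate $\|\mathcal U(t)f\|_\infty\lesssim t^{-m}\|f\|_{\dot B^{m+1}_{1,1}}$ gives the size $(\rho^2/td)^m$, and each $\partial_1$ costs $1/d$. For $y$-derivatives write $\partial_i=x_1^{-1}(Y_{1i}+y_i\partial_1)$. The rotation costs $s/\rho+\rho/d\lesssim\rho/d$ on the atom. It commutes with $\mathcal U$ up to operators $\partial_i|D|^{-1}\sin(t|D|)$, which obey the same estimates. So each $\partial_i$ costs $\tilde\rho/(td)=1/\tilde\rho$. This proves the claim.

Finally, $\rho^{2m}a_{d,\rho}$ is nondecreasing in $\rho$, and at most $O(1+\log(t/s))$ values of $\rho$ give the same $\tilde\rho$. This proves (a).

(c) Let $t'=t-s\ge3$, and let $E$ be the kernel of $|D|^{-1}\sin(t'|D|)$. Lorentz invariance gives
$$(\partial_{t'}-\partial_1)E=(1+x_1/t')\,\partial_{t'}E.$$
The left side has a multiplier of modulus at most $1$. By the supports, only the part of the kernel with $|x_1-t'|\le1$ matters. There $(1+x_1/t')^{-1}$ equals $\frac12$ plus a function of $x_1$ with Wiener norm $O(1/t')$. So $\partial_{t'}E$ can be replaced by a kernel with no larger support whose multiplier is bounded by $\frac12+C/t'$. ∎

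## 5. Creating the cusp from smooth data

Put $S=\sigma/\ell$ and $\Theta=(\tau-t_0)/\ell-2$. The initial slice is $S=\Theta+2$. Fix $\bar p\in(1,p)$ so close to $p$ that $T^{2(p-\bar p)}\le\ell^{p/2-1}$.

Let $\mathcal C$ be the class of functions satisfying
$$|\partial_S^j\partial_{\Theta,y}^\alpha f|\lesssim_*S^{-(j-\bar p)_+}\quad\text{for all }j,\alpha,$$
and having all derivatives bounded in $\Theta\le-1$. For such $f$,
$$|\partial_\sigma^j\partial_{\Theta,y}^\alpha f|\lesssim_*\ell^{-1-p/2}\sigma^{p-j}\qquad(j\ge2,\ \sigma\ge T^{-2}).\tag{5.1}$$

**Lemma 5.1.** Fix $M$. There are $\Theta_1=O_*(1)$ and a function $w$ on $\{t\ge t_0,\ \sigma>0,\ \Theta\le\Theta_1+1\}$, supported in $|y|\le2^{N+1}$, with the following properties.

(i) At $t=t_0$, $w$ is smooth up to $\sigma=0$, and $|\partial^jw|\lesssim_*\varepsilon\ell^{-j}$.

(ii) For $\sigma\ge T^{-2}$, the function $\Box w-\mathcal N(w_t)$ and its derivatives of order at most $L$ are $O_*(\varepsilon^M)$.

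(iii) The function $\mathsf v=(v_B+w_t)/\varepsilon$ satisfies $\sigma\lesssim_*\mathsf v\lesssim_*1$. Its derivatives of any order in $S\partial_S,\partial_\Theta,\partial_y$ are $O_*(\mathsf v^{1-\nu})$ for each $\nu>0$.

(iv) For $\Theta\ge\Theta_1$, the functions $w/(\ell\Lambda)$ and $w_\sigma/\Lambda$ are bounded in $\mathcal C$, and
$$|\partial_\sigma^j\partial_y^\alpha(w_\sigma+2\Lambda\mu\sigma^p)|\lesssim_*\Lambda\sigma^{p-j}(\log T)^{-2}\qquad(j\ge2,\ \sigma\ge T^{-2}).$$

*Proof.* Choose a smooth nondecreasing $\phi_0(s)$, equal to $0$ for $s\le0$, to $e^{-\log^2s}$ for small $s>0$, and to $1$ for $s\ge1$. Choose a smooth $\phi_1(y)$, nondecreasing in $|y|$, equal to $0$ for $|y|\le2^N$, to $e^{-1/(|y|-2^N)}$ just outside, and to $1$ for $|y|\ge2^{N+1}$. Put $h=2\mu/k^p$, fix $\Theta_1\ge1+\sup h$, and set
$$\phi=1-(1-\phi_0(-\Theta))\,(1-\phi_0(\Theta-h(y)))\,(1-\phi_1(y)).$$
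Every derivative of $\phi$ is $O_*(\phi^{1-\nu})$.

Work on $-2\le\Theta\le\Theta_1+1$, $0<S\le\Theta_1+3$, extending $b=v_B/\varepsilon$ smoothly to $t<t_0$. With $w=\varepsilon\ell W$ and $\mathsf v=b+\frac12(W_\Theta-W_S)$, we solve approximately
$$W_{S\Theta}=-\ell^2\Delta_yW-\ell\varepsilon^{p-1}(\mathsf v^p-b^p),\qquad\mathsf v=\phi b\ \text{ on }S=0.\tag{5.2}$$
Consider the model problem in which $W_{S\Theta}$ and $(W_\Theta-W_S)|_{S=0}$ are given, and $W$ vanishes at one end of the $\Theta$-interval. It is solved by three integrations: first for $W_S$, then for $W|_{S=0}$, then for $W$.

*Linear part.* Drop the last term of (5.2), and iterate the model problem from the upper end. This gives a smooth $W^0$ with bounded derivatives. It satisfies the boundary condition, vanishes for $\Theta\ge\Theta_1$, and has an error of any prescribed order in $\ell$.

*Nonlinear part.* Write $W=W^0+\ell\varepsilon^{p-1}X$, and iterate
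$$X_{S\Theta}=-\ell^2\Delta_yX-(\mathsf v^p-b^p),\qquad(X_\Theta-X_S)|_{S=0}=0,\qquad X|_{\Theta=-2}=0.$$
Suppose $X$ and $X_S$ are bounded in $\mathcal C$ and the boundary condition holds. Since $\varepsilon^{p-1}\le\ell$,
$$\mathsf v=\phi\,b|_{S=0}+\ell Sk(y)+\ell^2e,\qquad e\in\mathcal C,\quad e|_{S=0}=0.\tag{5.3}$$
Hence $\mathsf v\approx_*\phi+\ell S$, and (iii) holds.

Expand $\partial_S^j\partial_{\Theta,y}^\alpha\mathsf v^p$ by the chain rule. A term in which at most one factor carries $S$-derivatives is $O_*(S^{-(j-\bar p)_+})$. A term with $l\ge2$ such factors is $O_*(\mathsf v^{p-l-\nu}\ell^lS^{l-j})=O_*(S^{p-\nu-j})$. So $\mathsf v^p$ is bounded in $\mathcal C$.

The same calculation shows that $X\mapsto\mathsf v^p$ has Lipschitz constant $O_*(\varepsilon^{p-1})$. For a variation $\dot X$, treat $\ell(\dot X_\Theta-\dot X_S)=O_*(\ell S)$ as one more factor. Thus each iteration gains a factor $O_*(\ell)$ and loses finitely many derivatives. Finitely many iterations give (i)–(iii) and the first part of (iv).

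*The cusp.* For $\Theta\ge\Theta_1$,
$$w_\sigma/\Lambda=X_S=-\int_{-2}^\Theta(\mathsf v^p-b^p)\,d\Theta'+O_{\mathcal C}(\ell^2).$$
By (5.1), errors $O_{\mathcal C}(\ell^2)$ are acceptable in (iv). Outside $-1\le\Theta'\le h+1$ we have $\phi=1$, so the integrand is such an error. On that interval, the smooth term $b^p$ is acceptable too.

By (5.3), the integral of $\mathsf v^p$ over $[0,h]$ is $\sigma^p(hk^p+O_*(\ell))$, and this can be differentiated by $\sigma\partial_\sigma$ and $\partial_y$. Since $hk^p=2\mu$, this is the main term.

On the two remaining intervals substitute $\Theta'=-s$ and $\Theta'=h(y)+s$. Then $y$-derivatives do not fall on $\phi_0$, and $|\partial_y^\alpha\mathsf v|\lesssim_*(\log T)^C\mathsf v$. For $j\ge2$,
$$|\partial_\sigma^j\partial_y^\alpha\mathsf v^p|\lesssim_*(\log T)^C\big(\mathsf v^{p-2}\sigma^{2-j}+\ell^{1-p/2}\sigma^{p-j}\big).$$
Splitting at $\phi_0(s)=\sqrt\sigma$ gives
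$$\int_0^1\mathsf v^{p-2}ds\lesssim_*\sigma^{p-2}\Big(e^{-\sqrt{\frac12\log(1/\sigma)}}+\sigma^{1-p/2}\Big).$$
Since $\sigma\lesssim_*\ell$, the bracket is smaller than every power of $1/\log T$. ∎

## 6. The approximate solution

For $t\le(1+\delta)T$ define
$$D=H^{1-p}-(\tau/T)^\kappa,\qquad\tilde D=\tfrac\delta K\,\Xi(KD/\delta),\qquad Z=\Lambda\tau^{-p}\tilde D^{-\gamma}.$$
Here $\Xi$ is smooth and nondecreasing, with $\Xi=\frac12$ on $(-\infty,0]$ and $\Xi(x)=x$ for $x\ge1$. We use two regions, both closed under taking backward cones:

- **(I)** $x\in\Gamma_0(t)$ and $t\le T(1-2\delta/(\kappa K))$.
- **(II)** $x\in\Gamma_{1/T}(t)$ and $t\le T(1+c_1\delta)$.

In (I), $D\ge\delta/K$. In (II) with $t\ge T/2$, we have $4\sigma\tau+|y|^2\ge1$, so $1-H\gtrsim\delta$. We can therefore fix $c_1,c_2>0$, independent of $K$, such that $D\ge c_2\delta$ in (II). Thus $\tilde D=D$ in both regions.

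Regard $Z$ as a function of $(\tau,H)$. Where $\tilde D=D$, the choice of $T$ gives $Z_\tau+pZ/\tau=\frac12Z^p$ at fixed $H$. Also $H_{\sigma\tau}+\Delta_yH=pH_\sigma/\tau$. Hence, in (I) and (II),
$$\Box Z-\partial_tF(Z)=-Z_{HH}Q-\tfrac12\partial_\tau F(Z),\qquad Q=H_\sigma H_\tau+|\nabla_yH|^2.\tag{6.1}$$

Put $\mathfrak d=\min(1,\tilde D)$. By (3.1),
$$\mathfrak d\approx\delta+|1-t/T|+\min(1,N^{-1}\log_2\varrho).\tag{6.2}$$
Each $H$-derivative of $Z$ costs $1/(H\mathfrak d)$, and $t^{-1}\lesssim c_\delta/H\lesssim\mathfrak d$. So $Z$ has amplitude $\Lambda t^{-p}c_\delta\mathfrak d^{-\gamma-1}$.

Choose three cutoffs:

- $\zeta(q)$ equals $1$ for $q\le\frac14$ and $0$ for $q\ge\frac12$;
- $\chi(\Theta)$ rises from $0$ to $1$ on $[\Theta_1,\Theta_1+1]$;
- $\chi_0(t)$ rises from $0$ to $1$ inside $(t_0,t_0+\ell)$.

Set
$$\tilde w=(1-\chi)w,\qquad\tilde Z=\chi_0\zeta Z,\qquad z=\tilde w_t+\chi\tilde Z,\qquad v_a=v_B+z.$$
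For $t\ge t_1:=t_0+\ell(\Theta_1+3)$ we have $z=\zeta Z$. A direct computation gives
$$\Box z-\partial_t\mathcal N(z)=\partial_t(f_0+f_1)+E,\tag{6.3}$$
where
$$\begin{aligned}
f_0&=(1-\chi)(\Box w-\mathcal N(w_t)),\\
f_1&=\chi_\tau(w_\sigma+2\tilde Z)+(1-\chi)\mathcal N(w_t)+\chi\chi_0\zeta F(Z)-\mathcal N(z),\\
E&=\chi\Box\tilde Z-\partial_t(\chi\chi_0\zeta F(Z))-\partial_\tau(\chi_\tau\tilde Z).
\end{aligned}$$
We extend $E$ beyond (I) and (II) by using the right side of (6.1). Both $f_1$ and $E$ are supported in $\Theta\ge\Theta_1$.

**Lemma 6.1.** Write $E=E_0+E_1$, where $E_0=-1_{t\ge t_1}\zeta Z_{HH}Q$. Then
$$|\partial_1^j\partial_y^\alpha E_0|\lesssim\delta^2\,\frac\theta t\,\mathfrak d^{-\gamma-2}\varrho^{-|\alpha|}\omega_{j+1},\tag{6.4}$$
$$\int_{t_0}^{(1+\delta)T}\big(\|f_1\|_{\mathcal S}+\|E_1\|_{\mathcal S'}\big)\,dt\lesssim_*(\log T)^{-2}.\tag{6.5}$$

*Proof.* We have $|Z_{HH}|\lesssim\Lambda t^{-p}(t/T)^\kappa H^{p-2}\mathfrak d^{-\gamma-2}$. Since $Q=\xi H_\xi^2+|\nabla_yH|^2$,
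$$|\partial_1^j\partial_y^\alpha Q|\lesssim c_\delta^2\,t^{-1}\varrho^{-|\alpha|}\bar q^{-j-1}(\bar q/\sigma)^{(j+1-p)_+}.$$
Now (3.2) gives (6.4).

*The times $t\ge t_1$.* Note that $Z\lesssim_*A_1$. There are three errors.

1. The term $\zeta\partial_\tau F(Z)$ has $\mathcal S'$ norm $O_*(\theta t^{-2})$, because $\tau\partial_\tau H=\xi H_\xi$ obeys the same bounds as $H$.
2. The term $[\Box,\zeta]Z-\zeta_tF(Z)$ is supported where $q\approx1$. There $Z$ is smooth of size $O_*(\Lambda t^{-m})$, and $\partial_t+\partial_r$ gains $1/t$. Since $[\Box,\zeta]=-2\zeta'(\partial_t+\partial_r+m/r)$, the $\mathcal S'$ norm is $O_*(\varepsilon^{p-1}/t)$.
3. Where $\zeta=1$, we have $f_1=-\mathcal G(v_B,Z)$ with $\mathcal G(a,b)=(a+b)^p-a^p-b^p$. This function satisfies $|(a\partial_a)^i(b\partial_b)^l\mathcal G|\lesssim a^{p-1}b$. Where $\zeta\ne1$, we have $Z\ll v_B$ and the same bounds hold for $f_1$. So $\|f_1\|_{\mathcal S}\lesssim_*\varepsilon^{p-1}t^{-m(p-1)}$.

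Each of these integrates to at most a positive power of $\varepsilon$.

*The times $t\le t_1$.* Here $\varrho^{-|\alpha|}\omega_j\gtrsim_*\Lambda\sigma^{-(j-p)_+}+\varepsilon$. Call a term *negligible* if its $\partial_1^j\partial_y^\alpha$ derivatives are
$$\lesssim_*\varepsilon^p\ell^{-C}\big(\sigma^{-(j-2)_+}+\varepsilon^{p-1}\sigma^{-(j-p)_+}\big).$$
For terms of $E$, replace $j$ by $j+1$ on the right. A negligible term has norm $O_*(\ell)$ if $\eta$ is small. To see this, treat $\sigma^{2-p}\le\ell^{C+2}$ and its complement separately.

By Lemma 5.1(iv), (5.1) and (6.1), all nonlinear terms and all terms of $E$ are negligible. Here we use that $\sigma\ge\ell$ wherever $\chi\ne0$ and $\chi_0\ne1$. The cusp expansion of $H$ shows that $\chi_\tau(\tilde Z-\Lambda\mu\sigma^p)$ is negligible.

It remains to treat $\chi_\tau(w_\sigma+2\Lambda\mu\sigma^p)$. Expand $\partial_1^j=2^{-j}(\partial_\sigma+\partial_\tau)^j$. Every contribution is negligible except that of $\partial_\sigma^j$ with $j\ge2$. By Lemma 5.1(iv), that one has norm $O_*(\ell^{-1}(\log T)^{-2})$. Since $t_1-t_0=O_*(\ell)$, (6.5) follows. ∎

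For $t\ge t_1$ and $q\le\frac34$ we have
$$v_a\approx\Lambda t^{-p}H\mathfrak d^{-\gamma}+\varepsilon t^{-m}.$$
Let $V_\lambda(t)$ be the supremum of the right side on $\Gamma_\lambda(t)$. Then $v_a\approx V_q(t)$ there. Let $\tilde\zeta(q)$ equal $1$ for $q\le\frac12$ and $0$ for $q\ge\frac34$.

**Lemma 6.2.** Let $t\ge t_1$, and let $R$ vanish for $q\ge\frac12$.

(a) We have $\|\tilde\zeta F'(v_a)\|_\lambda\lesssim V_\lambda^{p-1}$. If $\|R\|_\lambda\le\nu V_\lambda$ for all $\lambda\ge\lambda_0$, with $\nu$ small, then for these $\lambda$
$$\|F'(v_a+R)-F'(v_a)\|_\lambda\lesssim\nu V_\lambda^{p-1}.$$

(b) If $T/2\le t\le(1-\delta)T$, then
$$\|F'(v_a)R\|_\lambda\le\Big(\frac{2(\gamma+1)}{T-t}+\frac CT\Big)\|R\|_\lambda.$$

*Proof.* (a) The function $v_a$ has amplitude $B=\Lambda t^{-p}c_\delta\mathfrak d^{-\gamma-1}+A_2$. By (3.1) and (6.2), $\sum_{\rho\ge\varrho}B(\rho)\lesssim v_a$. For $\psi\in C_c^\infty(0,\infty)$, the chain rule and Lemma 4.1(b) therefore give
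$$\|\tilde\zeta\,\psi(v_a/b)\|_0\lesssim_\psi1\quad\text{uniformly in }b>0.$$
The support of this function in $\Gamma_{\lambda_0}$ lies in some $\Gamma_{\lambda'}$ with $\lambda'\ge\lambda_0$ and $V_{\lambda'}\lesssim b$. Hence $\|\psi(v_a/b)R/v_a\|_{\lambda_0}\lesssim\nu$.

Now take a dyadic partition of unity in the values of $v_a$. On each piece expand $(1+R/v_a)^{p-1}$ in its binomial series, and sum over $b\lesssim V_\lambda$.

(b) We have
$$F'(Z)=\frac{2p\gamma\kappa}{\tau\,[((\tau/T)^{\kappa\gamma}H)^{1-p}-1]}.$$
Its polar part in $H$, with $\tau$ replaced by $t$, is
$$\Pi=\frac{2p\gamma^2\kappa}{t\,[1-(t/T)^{\kappa\gamma}H(\sigma t,y)]}.$$
The even extension of $H$ has a nonnegative Fourier transform, so its Wiener norm is $H(0,0)=1$. By the geometric series, multiplication by $\Pi$ has norm at most $2p\gamma/(T-t)+C/T$. Note that $p\gamma=\gamma+1$.

It remains to show that $\|\tilde\zeta(F'(v_a)-\Pi)\|_0\lesssim1/T$. Split smoothly into $H\le\frac12$ and $H\ge\frac14$. On the first set, each term is $O(1/T)$ by (a) and Lemma 4.1(b).

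The second set is bounded in the variables $(T\sigma,y)$, uniformly in $\varepsilon$. On it, $T^\gamma v_B$ and $(\tau-t)/T$ tend to zero with all derivatives as $\varepsilon\to0$. So the difference is $T^{-1}$ times a uniformly smooth function of $H$, plus $o(1/T)$. Lemma 4.1(b) completes the proof. ∎

## 7. The exact solution

Prescribe at $t=t_0$, on $\{x_1\ge t_0\}$, the Cauchy data of $u_B+\tilde w$. By Lemma 5.1(i), they extend to data in $C_c^\infty(B_{t_0+2})$ with $C^j$ norms $O_*(\varepsilon\ell^{-j-1})$.

**Proposition 7.1.** Let $u$ be a global solution with these data on $\{x_1\ge t_0\}$. Then $|u_t-v_a|\lesssim\delta^{1/2}v_a$ in (I) and (II), for $t\ge t_1$.

*Proof.* Put $\mathcal Df=\int_{t_0}^t\cos((t-s)|D|)f(s)\,ds$. At $t=t_0$ we have $z=\tilde w_t$ and $z_t=\Delta\tilde w+\mathcal N(z)+f_0+f_1$. By (6.3), the function $R=u_t-v_a$ therefore solves, in either region,
$$R=R_0-\mathcal Df_0+\mathcal D[F(v_a+R)-F(v_a)],\tag{7.1}$$
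where
$$R_0=-\mathcal Df_1-\int_{t_0}^t|D|^{-1}\sin((t-s)|D|)E(s)\,ds.$$
We construct a bounded solution of (7.1) that vanishes for $q\ge\frac12$ and obeys the claimed bound. It equals $u_t-v_a$ by finite speed and Gronwall's inequality in $L^2$. Below, $\lambda\ge0$ in (I) and $\lambda\ge1/T$ in (II).

*Step 1: improving the approximation for $t\le T/2$.* Lemmas 4.1(a) and 6.1 give $\|R_0\|_{\mathcal S}\lesssim\delta^2$. Put $r_0=0$ and
$$r_{i+1}=R_0+\mathcal D[F(v_a+r_i)-F(v_a)].$$
These functions are supported in $\Theta\ge\Theta_1$, $q\le\frac12$. There $v_a\approx\Omega$, and $v_a$ satisfies (4.1), with a loss $O_*(\ell^{-C})$ if $t\le t_1$.

We have $t\Omega^{p-1}\lesssim(t/T)^\kappa+\varepsilon^{p-1}\lesssim\theta^2$, which leaves room to absorb that loss. So for small $r,r'$ with this support, the chain rule gives
$$\|F(v_a+r)-F(v_a+r')\|_{\mathcal S}\lesssim t^{-1}\theta\,\|r-r'\|_{\mathcal S}.$$
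By Lemma 4.1(a), $\|r_{i+1}-r_i\|_{\mathcal S}\lesssim\delta^2\theta^i$.

Fix $I$ with $\kappa I/6\ge m+7$. This determines $L$. Then fix $M$ in Lemma 5.1 so that $\|\mathcal Df_0\|_0\le\delta^2\theta^IV_\lambda$.

*Step 2: solving for $t\le T/2$.* The remainder $\mathcal R=R-r_I$ must satisfy
$$\mathcal R=r_{I+1}-r_I-\mathcal Df_0+\mathcal D(a\mathcal R),\qquad a=\tilde\zeta\int_0^1F'(v_a+r_I+s\mathcal R)\,ds.$$
Assume $\|\mathcal R\|_\lambda\le\delta\theta^IV_\lambda$ for all $\lambda$. For $t\ge t_1$, Lemma 6.2(a) gives $\|a\|_\lambda\lesssim\theta/t$.

For $t\le t_1$, put $v=v_a+r_I$. Then $v/\varepsilon$ obeys the bounds of Lemma 5.1(iii) with respect to $\sigma\partial_1$ and $\partial_y$. A dyadic decomposition in $\sigma\ge T^{-2}$ gives
$$\|\tilde\zeta F'(v)\|_0\lesssim_*\varepsilon^{p-1}\log T,\qquad\|\tilde\zeta/v\|_0\lesssim_*\varepsilon^{-1}T^4.$$
Since $\|\mathcal R\|_\lambda\lesssim_*\varepsilon T^{-7}$ at these times, the binomial series gives $\|a\|_\lambda\le1$.

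Thus $\int_{t_0}^{T/2}\|a\|_\lambda dt\lesssim1$. The weight $\theta^IV_\lambda$ is increasing up to a constant. Gronwall's inequality gives $\|\mathcal R\|_\lambda\lesssim\delta^2\theta^IV_\lambda$, which improves the assumption.

The Picard iterates of this Volterra equation obey the same bounds. Their differences satisfy linear inequalities with the same coefficient bounds, so they converge. This remark also applies in Step 3.

*Step 3: solving for $t\ge T/2$.* Put
$$\mathfrak d_\lambda(t)=\delta+|1-t/T|+\min(1,N^{-1}\log_2(2+T\lambda)).$$
Then $V_\lambda(t)\approx V_\lambda(T/2)\mathfrak d_\lambda^{-\gamma}$ and $V_\lambda^{p-1}\lesssim1/(T\mathfrak d_\lambda)$.

Assume $\|R\|_\lambda\le\delta^{1/2}V_\lambda$ for all $\lambda$. Lemma 6.2 gives $\|F(v_a+R)-F(v_a)\|_\lambda\le2\alpha(t)\|R\|_\lambda$, where
$$\alpha(t)=\begin{cases}\dfrac{\gamma+1+C\delta^{1/2}}{T-t}+\dfrac CT,&t\le T(1-\mathfrak d_\lambda(T)),\\[2mm]\dfrac C{T\mathfrak d_\lambda(T)},&\text{otherwise.}\end{cases}$$
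The second interval has length $O(T\mathfrak d_\lambda(T))$, and $\delta^{-C\delta^{1/2}}$ is bounded. So
$$\exp\int_s^t\alpha\lesssim\big(\mathfrak d_\lambda(s)/\mathfrak d_\lambda(t)\big)^{\gamma+1}.\tag{7.2}$$

All sources before time $T/2$, together with $f_1$ and $E_1$, contribute $O(\delta^2V_\lambda(T/2))$ to $\|R(t)\|_\lambda$. For $f_0$ and $a\mathcal R$, this follows from Step 2 and the contraction property. For the others it follows from Lemma 4.1(a),(b).

Put $\Phi(t)=\sup_{T/2\le s\le t}\|R(s)\|_\lambda/V_\lambda(T/2)$. By (6.4) and Lemma 4.1(b),(c),
$$\Phi(t)\le C\delta^2+\frac{C\delta^2}T\int_{T/2}^t\mathfrak d_\lambda^{-\gamma-2}ds+\int_{T/2}^t\alpha\Phi\,ds+O_*\Big(\frac{\log T}T\Big)\Phi(t).$$
Absorb the last term; for small $\varepsilon$ this does not affect (7.2). Gronwall's inequality gives $\Phi\lesssim\delta^2\log(1/\delta)\,\mathfrak d_\lambda^{-\gamma-1}$. Since $\mathfrak d_\lambda\ge\delta$,
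$$\|R\|_\lambda\lesssim\delta\log(1/\delta)\,V_\lambda,$$
which improves the assumption. Taking $\lambda=q$ gives the pointwise bound. ∎

## 8. Proof of Theorem 2

Suppose that $u$ is a global solution as in Proposition 7.1. Introduce
$$X=\frac{x_1-T}{\delta T},\qquad\Sigma=T\sigma,\qquad\mathsf y=\delta^{-1/2}y,\qquad\mathsf V=(\delta T)^\gamma u_t.$$
The equation $\Box u_t=\partial_t|u_t|^p$ becomes
$$\mathsf V_{X\Sigma}+(\delta T^2)^{-1}\mathsf V_{XX}+\Delta_{\mathsf y}\mathsf V=\tfrac12\partial_\Sigma|\mathsf V|^p.\tag{8.1}$$

Take $\delta$ so small, depending on $K$, that Proposition 7.1 gives $|u_t-v_a|\le v_a/2$. The constants below are independent of $K$. Restrict to $|X|\le c_1/2$ and $|\mathsf y|\le1$. For $\Sigma\le2$ we then have $\mathsf V\approx(\delta/D)^\gamma$ at points of (I) and (II).

Points with $1\le\Sigma\le2$ lie in (II), so
$$|\mathsf V|\le C\qquad(1\le\Sigma\le2).\tag{8.2}$$
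Points with $X\le-2/(\kappa K)$ and $1/K\le\Sigma\le1$ lie in (I). There $D\le C\delta(|X|+\Sigma)$, because $H_1$ is Lipschitz. So at those points
$$|\mathsf V|^p\ge C^{-1}(|X|+\Sigma)^{-\gamma-1}.\tag{8.3}$$

Let $\psi(X,\mathsf y)\ge0$ be supported in the chosen set and equal to $1$ near the origin. Take it to be a high power of a cutoff, so that $|\nabla^{\le2}\psi|\le C\psi^{1/p}$. Let $\vartheta\in C^2$ equal $(1+\Sigma)_+^3$ for $\Sigma\le1$ and vanish for $\Sigma\ge2$. Then $0\le\vartheta\le\vartheta'$ for $\Sigma\le1$. Put
$$J=\int_{\Sigma\le1}|\mathsf V|^p\,\psi\,\vartheta',$$
which is finite because $p<2$ and $u$ has finite energy.

Test (8.1) against $\psi\vartheta$. By (8.2) and Hölder's inequality, $J\le C+CJ^{1/p}$, so $J\le C$. But (8.3) gives $J\ge C^{-1}K^{\gamma-1}$. Since $\gamma>1$, this is a contradiction for large $K$.

Fix such a $K$, and then $\delta$. Given $j$, take $\eta<1/(j+2)$ small. The data then tend to zero in $C^j$ as $\varepsilon\to0$. Their support lies in a fixed ball, which the scaling $u\mapsto\lambda^{\gamma-1}u(\lambda t,\lambda x)$ maps into any prescribed ball about the origin. Only the data in a subset of $\{x_1>0\}$ were used. Translating $t_0$ to $0$ proves (a).

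For (b), choose a sequence of distinct points $e_i\in S^{n-1}$, each isolated from the others. Choose disjoint balls $B_i$ centered at $e_i$, so small that $B_i$ misses $\{x\cdot e_j>1\}$ for all $j\ne i$.

By (a), scaling and a rigid motion, there are $(f_j,g_j)\in C_c^\infty(B_j)$ with $C^j$ norm at most $4^{-j}$, whose restriction to $\{x\cdot e_j>1\}$ rules out a global solution. Put
$$(f,g)=\sum_jj\,(f_j,g_j)\in C_c^\infty(\mathbb R^n).$$
On $\{x\cdot e_j>1\}$, the data $j^{-1}(f,g)$ agree with $(f_j,g_j)$. So (1.1) has no global solution for $\varepsilon=1/j$. ∎

## References

- [CDW] T. Cazenave, F. Dickstein, F. Weissler, *Non-regularity in Hölder and Sobolev spaces of solutions to the semilinear heat and Schrödinger equations*, Nagoya Math. J. 226 (2017).
- [CK] M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).
- [DLW] W. Dai, M. Liu, C. Wang, *Long-time existence for wave systems with derivative nonlinearities*, arXiv:2611.27078.
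- [DW] W. Dai, C. Wang, *Strichartz estimates for Klein–Gordon equations on asymptotically hyperbolic manifolds with applications*, arXiv:2610.11827.
- [G] R. Glassey, Mathematical Review of T. Sideris, *Global behavior of solutions to nonlinear wave equations in three dimensions*, Comm. PDE 8 (1983).
- [HT] K. Hidano, K. Tsutaya, *Global existence and asymptotic behavior of solutions for nonlinear wave equations*, Indiana Univ. Math. J. 44 (1995).
- [HWY] K. Hidano, C. Wang, K. Yokoyama, *The Glassey conjecture with radially symmetric data*, J. Math. Pures Appl. 98 (2012).
- [K] D. Kateb, *On the boundedness of the mapping $f\mapsto|f|^\mu$, $\mu>1$, on Besov spaces*, Math. Nachr. 248/249 (2003).
- [KT] S. Klainerman, D. Tataru, *On the optimal local regularity for Yang–Mills equations in $\mathbb R^{4+1}$*, J. Amer. Math. Soc. 12 (1999).
- [L] H. Lindblad, *Counterexamples to local existence for semi-linear wave equations*, Amer. J. Math. 118 (1996).
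- [LV] P.-L. Lions, C. Villani, *Régularité optimale de racines carrées*, C. R. Acad. Sci. Paris 321 (1995).
- [MT] J. Metcalfe, D. Tataru, *Global parametrices and dispersive estimates for variable coefficient wave equations*, Math. Ann. 353 (2012).
- [PT] B. Pineau, M. Taylor, *On the optimal Sobolev threshold for evolution equations with rough nonlinearities*, arXiv:2505.14966.
- [Tz] N. Tzvetkov, *Existence of global solutions to nonlinear massless Dirac system and wave equation with small data*, Tsukuba J. Math. 22 (1998).
- [W] C. Wang, *Sharp local well-posedness for quasilinear wave equations with spherical symmetry*, arXiv preprint, March 2020.
- [Z] Y. Zhou, *Blow up of solutions to the Cauchy problem for nonlinear wave equations*, Chinese Ann. Math. Ser. B 22 (2001).
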